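\documentclass{amsart}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsfonts}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\S{\mathbb S}
\def\E{\mathbb E}
\def\so{\mathfrak{so}}

\begin{document}
\title[Energy and symmetry of nodal solutions on spheres]{A three-bubble energy bound and symmetry for nodal solutions to the Yamabe equation in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for $n$ large, every nodal solution to the Yamabe equation on the round $n$-sphere has more than three times the energy of a positive solution. The bound known so far was twice this energy plus an unspecified amount. We also prove that low energy forces symmetry: given $\Lambda<e^2$ and $n$ large, a nodal solution with at most $\Lambda$ times the energy of a positive one depends, after a conformal transformation, on a number of coordinates bounded only in terms of $\Lambda$. This range contains the least nodal energy. The idea of the proof is to study the solutions of the linearized equation generated by the conformal group. A sharp trace inequality shows that there are few of them, which gives the symmetry. The symmetry then produces four low eigenvalues of a reduced operator, and an entropy estimate shows that these require more than three bubbles.

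\textsc{Key words: } Yamabe problem; nodal solution; energy gap; symmetry; linearized equation.

\textsc{2020 MSC: } 35B06, 35B33, 35J61, 53C21, 58J50.
\end{abstract}
\maketitle

\section{\textbf{Introduction}}

The purpose of this article is to measure how far the nodal solutions to the Yamabe equation on the round sphere lie above the positive ones, and to describe those which have low energy.

Let $n\geq3$ and $p=p_n:=\frac{n+2}{n-2}$. On the unit sphere $\S^n\subset\R^{n+1}$ we consider
\begin{equation}\label{Eq:Yamabe}
-\Delta u+\frac{n(n-2)}{4}u=\frac{n(n-2)}{4}|u|^{p-1}u,\qquad u\in H^1(\S^n).
\end{equation}
The stereographic projection identifies its solutions, up to a constant factor, with the finite energy solutions of $-\Delta U=|U|^{p-1}U$ in $\R^n$. The \emph{energy} of a solution is
\[
\mathcal E(u):=\int_{\S^n}|u|^{p+1}dV.
\]
If $T$ is a conformal diffeomorphism of $\S^n$, then $|\det dT|^{1/(p+1)}u\circ T$ is a solution with the same energy, which we call \emph{conformally equivalent} to $u$. The positive solutions, or \emph{bubbles}, are those equivalent to the constant $1$ \cite{o}. Their energy is $c_n:=Vol(\S^n)$.

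Many nodal, that is, sign changing, solutions are known. The first ones were found by W. Y. Ding \cite{di}. Others were obtained by variational methods in \cite{c,cf}, by gluing bubbles in \cite{dpmpp,ls}, and by a reduction to an ODE along isoparametric foliations by J. C. Fern\'andez and J. Petean \cite{fp}. In these works a symmetry, or a foliation, is imposed from the start. Much less is known about an arbitrary nodal solution. The basic quantity here is
\[
\mathfrak m_n:=\inf\{\mathcal E(u)\;:\;u\text{ is a nodal solution to }\eqref{Eq:Yamabe}\}.
\]
It is the level below which only bubbles can appear in the blow-up analysis of critical problems \cite[Chapter III.3]{st}.

Each nodal domain carries energy at least $c_n$, so $\mathfrak m_n\geq2c_n$. T. Weth \cite{weth} proved that $\mathfrak m_n\geq2c_n+\varepsilon_n$ for some $\varepsilon_n>0$. To our knowledge this has remained the best lower bound. It gives no value for $\varepsilon_n$ and it does not exclude that $\varepsilon_n/c_n\to0$. In the other direction, M. Clapp, A. Pistoia and T. Weth \cite{cpw} showed that $\mathfrak m_n<10c_n$ for $n\geq7$. Fern\'andez and Petean asked whether Weth's gap is large, and whether the least energy is that of one of their isoparametric solutions.

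Our first result answers the first question in high dimensions: the gap is larger than a whole bubble.

\begin{theorem}\label{Th:Gap}
There exists $n_0$ such that, for $n\geq n_0$, every nodal solution to \eqref{Eq:Yamabe} satisfies
\[
\mathcal E(u)>3c_n.
\]
More precisely,
\[
3.03\leq\liminf_{n\to\infty}\frac{\mathfrak m_n}{c_n}\leq\limsup_{n\to\infty}\frac{\mathfrak m_n}{c_n}<6.7.
\]
\end{theorem}

There are solutions with only two nodal domains \cite{fp}, so the third bubble cannot be found by counting them. The upper bound is a test function computation. Its role is to place $\mathfrak m_n$ in the range of our second result, which says that the symmetries assumed in the existence theory are, to a large extent, forced by the equation. Recall that $e^2=7.389\ldots$

\begin{theorem}\label{Th:Symmetry}
Let $1\leq\Lambda<e^2$. There exists $n_\Lambda$ such that, for $n\geq n_\Lambda$, every nodal solution to \eqref{Eq:Yamabe} with $\mathcal E(u)\leq\Lambda c_n$ is conformally equivalent to a solution which depends only on the coordinates $x_1,\ldots,x_d$, where
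\[
2\leq d\leq d_\Lambda:=\frac{(e^4-1)\Lambda}{e^2-\Lambda}.
\]
In particular, the latter solution is invariant under $O(n+1-d)$.
\end{theorem}

Nothing is assumed about the Morse index, the nodal set or the variational character of $u$. Some bound on the energy is needed: at the end of Section \ref{Sec:Proof} we show that, for $\Lambda>e^4$, no bound on $d$ independent of $n$ can hold. The two theorems have the following consequences.

\begin{corollary}\label{Cor}
\begin{enumerate}
\item There exists $\varepsilon>0$ such that $\mathfrak m_n\geq(2+\varepsilon)c_n$ for all $n\geq3$.
\item For $n$ large, every nodal solution whose energy is close enough to $\mathfrak m_n$, and in particular any least energy nodal solution, is conformally equivalent to one which depends on at most $521$ coordinates.
\end{enumerate}
\end{corollary}

\begin{proof}
For (1) use Theorem \ref{Th:Gap} if $n\geq n_0$, and Weth's theorem in the finitely many other dimensions. For (2) apply Theorem \ref{Th:Symmetry} with $\Lambda=6.7$, for which $d_\Lambda<522$.
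\end{proof}

Thus the search for the least nodal energy is reduced to a problem in a bounded number of variables. The $O(2)\times O(n-1)$-invariant solutions of \cite{fp} correspond to the smallest possible value $d=2$. We do not decide whether one of them has least energy. We also do not know whether $\mathfrak m_n>3c_n$ in low dimensions. Our arguments are quantitative and $n_0$ could be computed from them, but it would be large.

Let us describe the proof. Every conformal vector field $X$ generates a solution $Z_X$ of the linearized equation at $u$. These functions are usually studied in connection with nondegeneracy \cite{dkm,mw,np}. We use them in two other ways. First, a sharp trace inequality of C. Morpurgo \cite{mo} implies that the kernel of the linearized operator has dimension $o(n^2)$ when $\mathcal E(u)\leq\Lambda c_n$ and $\Lambda<e^2$. Since there are $n(n+1)/2$ independent rotations, most of them must fix $u$. It follows that $u$ is $O(k)$-invariant with $k=n-o(n)$. The principle that spectral information on the linearized operator yields symmetry goes back to results for solutions of low Morse index, such as \cite{pw}, where it is implemented by reflections.

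Next, we restrict the linearized operator to the first spherical harmonics of $\S^{k-1}$. There the functions $Z_X$ give a kernel of dimension at least $d+1$, where $d=n+1-k\geq2$, and there is also a ground state below it. So we have at least four nonpositive eigenvalues. The linearized potential is $p$ times the original one, which loses a factor $p^{n/2}\approx e^2$ in the energy. We recover this factor from an improved Sobolev inequality for first harmonics. Finally, we prove that four eigenvalues need more than three bubbles of potential, and that a large number of them needs almost $e^2$ bubbles. For this we apply the Sobolev inequality to random nonlinear functions of the eigenfunctions.

The paper has the following structure. In Section \ref{Sec:Linearized} we bound the kernel of the linearized operator and obtain a first symmetry result. Section \ref{Sec:Eigenvalues} contains the lower bounds for a potential with several eigenvalues. In Section \ref{Sec:Proof} we combine both to prove Theorems \ref{Th:Gap} and \ref{Th:Symmetry}. Two explicit computations are left to Appendix A.

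\section{The linearized equation and the symmetry of solutions}\label{Sec:Linearized}

We set $a:=\frac{n(n-2)}4$, $q:=p+1=\frac{2n}{n-2}$ and $L:=1-a^{-1}\Delta$. We write $d\sigma=dV/c_n$ for the uniform probability measure on $\S^n$, $|\cdot|_r$ for the norm of $L^r(\sigma)$, and
\[
\Vert\psi\Vert^2:=\int_{\S^n}\left(a^{-1}|\nabla\psi|^2+\psi^2\right)d\sigma.
\]
With this notation, the sharp Sobolev inequality \cite{a} reads
\begin{equation}\label{Eq:Sobolev}
|\psi|_q^2\leq\Vert\psi\Vert^2,\qquad\psi\in H^1(\S^n).
\end{equation}

A solution $u$ to \eqref{Eq:Yamabe} is of class $C^3$, by standard regularity theory and because $t\mapsto|t|^{p-1}t$ has a locally H\"older continuous derivative. It satisfies
\[
Lu=Wu,\qquad\text{where } W:=|u|^{p-1}\quad\text{and}\quad\int_{\S^n}W^{n/2}d\sigma=\frac{\mathcal E(u)}{c_n}.
\]
Differentiating the equation along the flow of a conformal vector field $X$, we get
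\begin{equation}\label{Eq:Linearized}
LZ_X=pWZ_X,\qquad Z_X:=Xu+\frac1q(\operatorname{div}X)u.
\end{equation}

For any continuous $W\geq0$, $W\not\equiv0$, let $\lambda_1(W)\leq\lambda_2(W)\leq\cdots$ be the eigenvalues of the problem $L\psi=\lambda W\psi$, repeated according to multiplicity. The following inequality is due to Morpurgo \cite{mo}. We recall why it holds.

\begin{proposition}\label{Prop:Trace}
For every integer $s>n/2$,
\[
\sum_j\lambda_j(W)^{-s}\leq\left(\int_{\S^n}W^{n/2}d\sigma\right)^{2s/n}\sum_j\lambda_j(1)^{-s}.
\]
\end{proposition}

\begin{proof}
The left-hand side is the trace of $(W^{1/2}L^{-1}W^{1/2})^s$. In stereographic coordinates it is a constant multiple of
\[
\mathcal T(V):=\int_{(\R^n)^s}\prod_{i\in\mathbb Z/s\mathbb Z}V(x_i)|x_i-x_{i+1}|^{2-n}\,dx_1\cdots dx_s,\qquad V:=\frac{4W}{(1+|x|^2)^2},
\]
and $\int_{\R^n}V^{n/2}dx=\int_{\S^n}W^{n/2}dV$. Rotations of $\S^n$ preserve $\mathcal T$. The symmetric decreasing rearrangement of $V$ does not decrease it, by the Brascamp--Lieb--Luttinger inequality \cite[Theorem 3.8]{ll}. By the competing symmetries theorem of E. Carlen and M. Loss \cite{cl}, \cite[Theorem 4.6]{ll}, alternating the rearrangement with a suitable rotation gives a sequence of weights which converges in $L^{n/2}$ to the constant weight with the same norm as $W$. All these weights are bounded by $\max W$, and $\mathcal T$ is finite for a constant weight because $s>n/2$. We conclude by dominated convergence along a subsequence.
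\end{proof}

We apply this with $s$ of order $n\log n$. Here and below we use that $p^{n/2}\to e^2$ as $n\to\infty$.

\begin{lemma}\label{Lemma:Counting}
Given $1\leq\Lambda<e^2$, there exists $\alpha<2$ such that the following holds for $n$ large. If $\int W^{n/2}d\sigma\leq\Lambda$, then the number $N$ of eigenvalues $\lambda_j(W)\leq p$ is at most $n^\alpha$.
\end{lemma}

\begin{proof}
Fix $\delta\in(0,1)$ with $2+\log\Lambda<4(1-\delta)$, and let $s$ be the least integer such that
\[
s\geq\frac{n\log n}{4(1-\delta)}.
\]
On spherical harmonics of degree $l$ the operator $L$ has the eigenvalue
\[
\frac{(n+2l)(n+2l-2)}{n(n-2)}\geq\left(1+\frac{2l}n\right)^2,
\]
with multiplicity at most $\binom{n+l}{l}$. Hence
\[
\sum_j\lambda_j(1)^{-s}\leq\sum_{l\geq0}\binom{n+l}{l}\left(1+\frac{2l}n\right)^{-2s}.
\]
If $l\leq\delta n$, then $\log(1+2l/n)\geq(1-\delta)2l/n$, so $(1+2l/n)^{-2s}\leq n^{-l}$. These terms add up to at most $(1-1/n)^{-n-1}$, which tends to $e$. If $l>\delta n$, then
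\[
\binom{n+l}{l}\leq e^n\left(1+\frac ln\right)^n\leq\left(1+\frac{2l}n\right)^{Cn},\qquad C:=1+\frac1{\log(1+2\delta)}.
\]
For $n$ large we have $2s\geq(C+1)n$, and then these terms add up to at most $\sum_{l>\delta n}(1+2l/n)^{-n}$, which tends to $0$. Thus $\sum_j\lambda_j(1)^{-s}\leq3$ for $n$ large.

Proposition \ref{Prop:Trace} now gives $N\leq3(p^{n/2}\Lambda)^{2s/n}$, and so
\[
\log N\leq\left(\frac{2+\log\Lambda}{2(1-\delta)}+o(1)\right)\log n.
\]
The lemma follows from the choice of $\delta$.
\end{proof}

Results saying that a large subgroup of the orthogonal group contains a standard $SO(k)$ go back to D. Montgomery and H. Samelson \cite{ms}. We need a simple quantitative version. The last step of its proof is an argument of H. Flanders \cite{fl}.

\begin{lemma}\label{Lemma:Subalgebra}
Let $\mathfrak k$ be a Lie subalgebra of $\so(n+1)$ of codimension $N$. Then there is a subspace $V\subset\R^{n+1}$ of codimension at most $8N/(n-1)$ such that $\so(V)\subset\mathfrak k$.
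\end{lemma}

\begin{proof}
Let $\mathfrak k^\perp$ be the orthogonal complement of $\mathfrak k$ for the trace form, so that $[\mathfrak k,\mathfrak k^\perp]\subset\mathfrak k^\perp$. Choose $B\in\mathfrak k^\perp$ of maximal rank $r$, and set $V:=\ker B$. On the one hand,
\[
\dim[B,\so(n+1)]\leq\dim[B,\mathfrak k]+\dim[B,\mathfrak k^\perp]\leq2N.
\]
On the other hand, a skew-symmetric matrix which commutes with $B$ preserves $V$ and $V^\perp$. On $V^\perp$ it commutes with the orthogonal complex structure $B(-B^2)^{-1/2}$. So the centralizer of $B$ is contained in a copy of $\so(V)\oplus\mathfrak u(r/2)$, and
\[
2N\geq\binom{n+1}2-\binom{n+1-r}2-\frac{r^2}4=r\left(n+\frac12-\frac{3r}4\right)\geq\frac{r(n-1)}4.
\]
This is the bound on the codimension $r$ of $V$.

Now take any $B'\in\mathfrak k^\perp$ and write $B+tB'$ in blocks according to $V^\perp\oplus V$. For small $t$ the first diagonal block is invertible. Its Schur complement is $tB'_{VV}+O(t^2)$, where $B'_{VV}$ is the second diagonal block of $B'$. This complement must vanish, since the rank of $B+tB'$ cannot exceed $r$. Hence $B'_{VV}=0$. This means that $\so(V)$ is orthogonal to $\mathfrak k^\perp$, that is, $\so(V)\subset\mathfrak k$.
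\end{proof}

Given a function $u$ on $\S^n$, we denote by $d(u)$ the least $d$ such that, after a rotation, $u$ depends only on $x_1,\ldots,x_d$.

\begin{corollary}\label{Cor:First symmetry}
Let $1\leq\Lambda<e^2$. For $n$ large, every nontrivial solution to \eqref{Eq:Yamabe} with $\mathcal E(u)\leq\Lambda c_n$ satisfies $d(u)\leq n/2$.
\end{corollary}

\begin{proof}
View the elements of $\so(n+1)$ as Killing fields, and let $\mathfrak k$ be the subalgebra of those with $Xu=0$. By \eqref{Eq:Linearized} and Lemma \ref{Lemma:Counting}, its codimension is at most $n^\alpha$. By Lemma \ref{Lemma:Subalgebra}, $u$ is invariant under $SO(V)$ for a subspace $V$ of codimension at most $8n^\alpha/(n-1)$. This is less than $n/2$ for $n$ large. Since $SO(V)$ acts transitively on the spheres of $V$, $u(x)$ depends only on the projection of $x$ onto $V^\perp$.
\end{proof}

\section{Several eigenvalues and the size of the potential}\label{Sec:Eigenvalues}

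In this section $n\geq3$ is arbitrary. Write $x=(x',x'')\in\R^d\times\R^k$, with $d+k=n+1$ and $k\geq2$, and set
\[
\rho:=|x''|,\qquad\theta:=x''/\rho\in\S^{k-1}.
\]
Let $\mathcal H$ be the Hilbert space of functions $\phi\in H^1(\S^n)$ which depend only on $x'$ and satisfy $\phi/\rho\in L^2$, with the quadratic form
\[
Q(\phi):=\Vert\phi\Vert^2+\frac{k-1}{a}\int_{\S^n}\frac{\phi^2}{\rho^2}\,d\sigma.
\]
Cutting off at $\rho=\varepsilon$ shows that the functions vanishing near $\{\rho=0\}$ are dense in $\mathcal H$. Consequently, $\phi\,g(\theta)\in H^1(\S^n)$ for every $\phi\in\mathcal H$ and every smooth $g$ on $\S^{k-1}$, and
\begin{equation}\label{Eq:Product}
|\nabla(\phi\,g(\theta))|^2=g(\theta)^2|\nabla\phi|^2+\frac{\phi^2}{\rho^2}|\nabla g|^2(\theta).
\end{equation}
In particular $Q(\phi)=\sum_j\Vert\theta_j\phi\Vert^2$, so $Q$ is the form induced by $L$ on the first harmonics of $\S^{k-1}$. For real $m>0$ define
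\[
\beta_m:=\frac{e^2m}{m+e^4-1}.
\]
This number increases to $e^2$ as $m\to\infty$. The goal of the section is the following estimate.

\begin{theorem}\label{Th:Eigenvalues}
Let $W\geq0$ be continuous, let $\lambda>0$, and let $F\subset\mathcal H$ be a subspace of dimension $m\geq2$ such that $Q(\phi)\leq\lambda\int W\phi^2d\sigma$ for all $\phi\in F$. Then
\[
\lambda^{n/2}\int_{\S^n}W^{n/2}d\sigma\geq\beta_k\beta_m.
\]
If $m\geq4$, the left-hand side is also at least $3.03\,\beta_k$.
\end{theorem}

The strategy is to replace a basis of $F$ by a random scalar function which has the same value of $Q$ on average, but is more concentrated. We measure the concentration by an entropy. The entropy of coherent states \cite{lieb} and the averages over random states in \cite{jrw} are the models for this computation.

We use two families of smooth functions $g_\omega\geq0$ on $\S^{m-1}$, depending on a random parameter $\omega$. The expectation in $\omega$ is denoted by $\E$.
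\begin{itemize}
\item[(A)] For $m\geq2$, $\omega$ is a standard Gaussian vector in $\R^m$ and $g_\omega(y):=e^{\omega\cdot y-1}$.
\item[(B)] For $m=3$, $\omega$ is uniformly distributed on $\S^2$ and $g_\omega(y):=3\left(\frac{1+\omega\cdot y}2\right)^4$.
\end{itemize}
For every $y\in\S^{m-1}$ and every tangent vector $\tau$ at $y$, both families satisfy
\begin{equation}\label{Eq:Family}
\E\,g_\omega(y)^2=1,\qquad\E\,(dg_\omega(\tau))^2=|\tau|^2,\qquad\E\,g_\omega(y)^2\log g_\omega(y)^2=h,
\end{equation}
with $h=2$ in case (A) and $h=\log9-\frac89$ in case (B). In case (A) these are Gaussian integrals, since $\omega\cdot y$ and $\omega\cdot\tau$ are independent. In case (B) the variable $s=\frac{1+\omega\cdot y}2$ is uniform on $[0,1]$, and we have $g_\omega^2=9s^8$ and $|\nabla g_\omega|^2=144s^7(1-s)$. The last function has mean $2$, and the second identity follows by invariance under the rotations fixing $y$.

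For a probability measure $\mu$ on $\S^{m-1}$ set
\[
P_\omega:=\int g_\omega^2\,d\mu,\qquad I(\mu):=h-\E\,P_\omega\log P_\omega.
\]
Note that $\E P_\omega=1$ and that $P_\omega>0$ almost surely.

\begin{lemma}\label{Lemma:Entropy}
Suppose that $\int y_iy_j\,d\mu=\delta_{ij}/m$ for all $i,j$.
\begin{enumerate}
\item For the family (A) we have $e^{I(\mu)}\geq\beta_m$.
\item If $m=3$ and $\int y\,d\mu=0$, then for the family (B) we have $e^{I(\mu)}\geq3.03$.
\end{enumerate}
\end{lemma}

\begin{proof}
For the family (A), $\E\,g_\omega(y)^2g_\omega(y')^2=e^{4y\cdot y'}$. The hypothesis gives
\[
\iint(y\cdot y')^2d\mu\,d\mu=\frac1m,\qquad\iint y\cdot y'\,d\mu\,d\mu=\left|\int y\,d\mu\right|^2\leq\frac1m.
\]
Since $e^{4t}\leq1+4t+(e^4-5)t^2$ on $[-1,1]$, we get $\E P_\omega^2\leq1+(e^4-1)/m$. By Jensen's inequality, $\E\,P_\omega\log P_\omega\leq\log\E P_\omega^2$. This proves (1). Part (2) is proved in Lemma \ref{Lemma:A1}.
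\end{proof}

Extend $g_\omega$ to $\R^m$ by $G_\omega(z):=|z|\,g_\omega(z/|z|)$ and $G_\omega(0):=0$. This function is Lipschitz, and it is smooth away from the origin. Differentiating the first identity in \eqref{Eq:Family} gives $\E\,g_\omega\,dg_\omega=0$. Hence
\begin{equation}\label{Eq:Isometry}
\E\,G_\omega(z)^2=|z|^2,\qquad\E\,(dG_\omega(z)\zeta)^2=|\zeta|^2\qquad\text{for }z\neq0,\ \zeta\in\R^m.
\end{equation}

\begin{lemma}\label{Lemma:Jensen}
Let $(M,\sigma)$ be a probability space, let $W\geq0$ be bounded, and let $\Phi\in L^q(M,\R^m)$ satisfy $\int W|\Phi|^2d\sigma=1$. Let $\mu$ be the image of the measure $W|\Phi|^2\sigma$ under $\Phi/|\Phi|$. Then, for either family,
\[
\left(\E\,|G_\omega(\Phi)|_q^2\right)^{n/2}\int_MW^{n/2}d\sigma\geq e^{I(\mu)}.
\]
\end{lemma}

\begin{proof}
Set $\nu:=W|\Phi|^2\sigma$ and $\ell:=\log\left(|\Phi|^2W^{1-n/2}\right)$, which is defined $\nu$-almost everywhere. We have
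\[
\int e^{-\ell}d\nu\leq\int W^{n/2}d\sigma,\qquad\int e^{2\ell/(n-2)}d\nu\leq\int|\Phi|^qd\sigma.
\]
So $\ell\in L^1(\nu)$ and, by Jensen's inequality,
\begin{equation}\label{Eq:ell}
\int\ell\,d\nu\geq-\log\int W^{n/2}d\sigma.
\end{equation}
Write $g$ for $g_\omega(\Phi/|\Phi|)$, so that $\int g^2d\nu=P_\omega$. Jensen's inequality for the probability measure $g^2\nu/P_\omega$ gives
\[
|G_\omega(\Phi)|_q^q\geq\int g^2\left(g^2e^\ell\right)^{\frac2{n-2}}d\nu\geq P_\omega\exp\left(\frac{2}{(n-2)P_\omega}\int g^2(\log g^2+\ell)\,d\nu\right).
\]
Raising this to the power $2/q=1-2/n$, we obtain
\[
|G_\omega(\Phi)|_q^2\geq P_\omega\exp\left(\frac2n\left[\frac1{P_\omega}\int g^2(\log g^2+\ell)\,d\nu-\log P_\omega\right]\right).
\]
Now take expectations and apply Jensen's inequality in $\omega$, with the probability density $P_\omega$. By \eqref{Eq:Family},
\[
\E\,|G_\omega(\Phi)|_q^2\geq\exp\left(\frac2n\left[h+\int\ell\,d\nu-\E\,P_\omega\log P_\omega\right]\right).
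\]
Together with \eqref{Eq:ell}, this is the assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th:Eigenvalues}]
The proof has three steps.

\textbf{Step 1.} \emph{Every $\phi\in\mathcal H$ satisfies $Q(\phi)\geq\beta_k^{2/n}|\phi|_q^2$.}

Take the family (A) on $\S^{k-1}$. By \eqref{Eq:Family}, $\E|\nabla g_\omega|^2=k-1$, so \eqref{Eq:Product} gives $\E\Vert\phi\,g_\omega(\theta)\Vert^2=Q(\phi)$. Under $\sigma$, the variable $\theta$ is uniform on $\S^{k-1}$ and independent of $x'$. Hence \eqref{Eq:Sobolev} yields
\[
Q(\phi)\geq\E\,|\phi\,g_\omega(\theta)|_q^2=|\phi|_q^2\;\E\,|g_\omega|_{L^q(\S^{k-1})}^2,
\]
where $\S^{k-1}$ carries its uniform probability measure. Apply Lemma \ref{Lemma:Jensen} on this sphere, with weight $1$ and $\Phi$ the inclusion in $\R^k$. By Lemma \ref{Lemma:Entropy}(1), the last expectation is at least $\beta_k^{2/n}$.

\textbf{Step 2.} \emph{The bound $\beta_k\beta_m$ holds.}

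The form $\int W\phi^2d\sigma$ is positive definite on $F$. Choose a basis $\Phi=(\phi_1,\ldots,\phi_m)$ with $\int W\phi_i\phi_j\,d\sigma=\delta_{ij}/m$. Then $\sum_iQ(\phi_i)\leq\lambda$, and the measure $\mu$ of Lemma \ref{Lemma:Jensen} satisfies $\int y_iy_j\,d\mu=\delta_{ij}/m$.

The functions $G_\omega(\Phi)$ belong to $\mathcal H$. On $\{\Phi=0\}$ both $\nabla\Phi$ and $\nabla G_\omega(\Phi)$ vanish almost everywhere. So the chain rule and \eqref{Eq:Isometry} give $\E\,Q(G_\omega(\Phi))=\sum_iQ(\phi_i)$. By Step 1,
\[
\lambda\geq\beta_k^{2/n}\;\E\,|G_\omega(\Phi)|_q^2,
\]
and Lemma \ref{Lemma:Jensen} gives
\begin{equation}\label{Eq:General bound}
\lambda^{n/2}\int_{\S^n}W^{n/2}d\sigma\geq\beta_k\,e^{I(\mu)}.
\end{equation}
This holds for the family (A) and, if $m=3$, for the family (B). We conclude by Lemma \ref{Lemma:Entropy}(1).

\textbf{Step 3.} \emph{If $m\geq4$, the bound $3.03\,\beta_k$ holds.}

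We may assume that $m=4$. Let $\Psi=(\psi_1,\ldots,\psi_4)$ be a basis of $F$ with $\int W\psi_i\psi_j\,d\sigma=\delta_{ij}$. For $v\in\S^3$ set
\[
\Psi_v:=\Psi-(\Psi\cdot v)v,\qquad b(v):=\int_{\S^n}W|\Psi_v|\Psi_v\,d\sigma.
\]
Then $b$ is continuous, $b(v)\perp v$ and $b(-v)=b(v)$. Suppose that $b$ has no zero. Then $b/|b|:\S^3\to\S^3$ is homotopic to the identity through $v\cos t+(b/|b|)\sin t$, so it has degree one. But it is an even map, so its degree is even. Therefore $b(v)=0$ for some $v$.

Let $\Phi$ be the vector of components of $\Psi_v/\sqrt3$ in an orthonormal basis of $v^\perp$. It is a basis of a three-dimensional subspace of $F$, normalized as in Step 2, and its measure $\mu$ satisfies $\int y\,d\mu=b(v)/3=0$. The bound follows from \eqref{Eq:General bound} and Lemma \ref{Lemma:Entropy}(2).
\end{proof}

\section{More than three bubbles: proof of the main Theorems}\label{Sec:Proof}

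We first show that a symmetric nodal solution always provides a subspace as in Theorem \ref{Th:Eigenvalues}. This holds in every dimension.

\begin{proposition}\label{Prop:Symmetric}
Let $n\geq3$ and let $u$ be a nodal solution to \eqref{Eq:Yamabe} such that
\begin{equation}\label{Eq:Centered}
\int_{\S^n}x\,|u|^qd\sigma=0.
\end{equation}
Set $d:=d(u)$ and $k:=n+1-d$, and suppose that $k\geq2$. Then $d\geq2$ and
\[
\frac{\mathcal E(u)}{c_n}\geq\frac{\beta_k}{p^{n/2}}\max\{3.03,\ \beta_{d+2}\}.
\]
\end{proposition}

\begin{proof}
If $d\leq1$, a stereographic projection turns $u$ into a radial $C^2$ solution of $-\Delta U=a|U|^{p-1}U$ in $\R^n$. Such a solution is determined by $U(0)$, so it is zero or plus or minus a bubble. Hence $d\geq2$.

After a rotation we have $u(x)=v(x')$, where $v$ is continuous on the closed unit ball of $\R^d$ and of class $C^3$ in its interior. We use the notation of Section \ref{Sec:Eigenvalues}, with $W=|u|^{p-1}$. We write $\theta_j=x_j/\rho$ for $j>d$. On $\{\rho>0\}$ define
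\[
\phi_0:=\rho\left(x'\cdot\nabla v+\frac{n-2}2v\right),\qquad\phi_i:=\rho\,\partial_iv,\quad i=1,\ldots,d.
\]

\textbf{Step 1.} \emph{Each $\phi_i$ lies in $\mathcal H$, and $Q(\phi_i,\varphi)=p\int W\phi_i\varphi\,d\sigma$ for all $\varphi\in\mathcal H$.}

For $j>d$ consider the conformal vector fields
\[
X_{0j}:=-\nabla x_j=x_jx-e_j,\qquad X_{ij}:=x_je_i-x_ie_j,\quad i=1,\ldots,d.
\]
We have $\operatorname{div}X_{0j}=nx_j$ and $\operatorname{div}X_{ij}=0$. Hence
\[
Z_{ij}:=Z_{X_{ij}}=\theta_j\phi_i,\qquad i=0,\ldots,d.
\]
The function $Z_{ij}$ is of class $C^2$ on $\S^n$ and odd in $x_j$, so $|Z_{ij}|\leq C\rho$. It follows that $\phi_i=\sum_j\theta_jZ_{ij}$ is Lipschitz and $|\phi_i|\leq C\rho$. Thus $\phi_i\in\mathcal H$. Now test the equation \eqref{Eq:Linearized} for $Z_{ij}$ with $\theta_j\varphi$ and add over $j$. Since $\sum_j\theta_j^2=1$ and $\sum_j|\nabla\theta_j|^2=(k-1)/\rho^2$, we get the claimed identity.

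\textbf{Step 2.} \emph{The functions $\phi_0,\ldots,\phi_d$ are linearly independent.}

Suppose that $\sum_{i=0}^dt_i\phi_i=0$. Fix $j>d$ and let $X:=\sum_{i=0}^dt_iX_{ij}$. Then $Z_X=0$, and so
\[
\operatorname{div}(|u|^qX)=q|u|^{q-2}uZ_X=0.
\]
Multiplying by $x_j$ and integrating by parts, we find
\[
t_0\int_{\S^n}(1-x_j^2)|u|^qd\sigma+\sum_{i=1}^dt_i\int_{\S^n}x_i|u|^qd\sigma=0.
\]
By \eqref{Eq:Centered}, $t_0=0$. Then $\sum_{i=1}^dt_i\partial_iv=0$ in the unit ball. If some $t_i$ were nonzero, $u$ would depend on only $d-1$ coordinates after a rotation. This contradicts the definition of $d(u)$.

\textbf{Step 3.} \emph{There is a subspace $F\subset\mathcal H$ of dimension $d+2$ on which $Q(\phi)\leq p\int W\phi^2d\sigma$.}

The embedding $\mathcal H\subset L^2$ is compact, so the infimum $\lambda_*$ of $Q(\phi)/\int W\phi^2d\sigma$ is attained at some $\phi_*$. For any minimizer $\phi$, the function $|\phi|$ is also a minimizer. Since $W$ is $O(k)$-invariant, $|\phi|$ solves a linear elliptic equation with locally bounded coefficients on the connected set $\{\rho>0\}$. By the Harnack inequality it is positive there. Therefore no minimizer changes sign, and the eigenvalue $\lambda_*$ is simple.

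By Steps 1 and 2, $p$ is an eigenvalue of multiplicity at least $d+1$. Hence $\lambda_*<p$, and $\phi_*$ is orthogonal to $\phi_0,\ldots,\phi_d$ for both quadratic forms. We take for $F$ the span of $\phi_*,\phi_0,\ldots,\phi_d$.

As $d+2\geq4$, the proposition now follows from Theorem \ref{Th:Eigenvalues} with $\lambda=p$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{Th:Symmetry}.}]
Let $u$ be a nodal solution with $\mathcal E(u)\leq\Lambda c_n$. By Hersch's lemma \cite{he}, we may assume \eqref{Eq:Centered} after passing to a conformally equivalent solution. For $n$ large, Corollary \ref{Cor:First symmetry} gives $d=d(u)\leq n/2$, so $k\geq n/2$. By Proposition \ref{Prop:Symmetric}, $d\geq2$ and
\begin{equation}\label{Eq:Final}
\frac{\mathcal E(u)}{c_n}\geq\eta_n\max\{3.03,\ \beta_{d+2}\},\qquad\text{where }\eta_n:=\frac{\beta_{n/2}}{p^{n/2}}\to1.
\end{equation}
The number $d_\Lambda$ is the solution of $\beta_{d_\Lambda}=\Lambda$. So $\eta_n\beta_{d_\Lambda+2}>\Lambda$ for $n$ large, and then \eqref{Eq:Final} forces $d\leq d_\Lambda$.
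\end{proof}

For the upper bound we use a result of Clapp and Fern\'andez. Set $Y(\psi):=\Vert\psi\Vert^2/|\psi|_q^2$, and let $\Gamma=O(l)\times O(n+1-l)$ with $2\leq l\leq n-1$. Suppose that $\psi_+,\psi_-\in H^1(\S^n)$ are nonzero, $\Gamma$-invariant and satisfy $\psi_+\psi_-=0$. Then \cite[Theorems 2.2 and 2.3]{cf}, applied to the span of these two functions, give a $\Gamma$-invariant nodal solution $u$ to \eqref{Eq:Yamabe} with
\begin{equation}\label{Eq:Upper}
\frac{\mathcal E(u)}{c_n}\leq Y(\psi_+)^{n/2}+Y(\psi_-)^{n/2}.
\end{equation}

\begin{proof}[\textbf{Proof of Theorem \ref{Th:Gap}.}]
Take $\Lambda=3.03$. For $n$ large, a nodal solution either has $\mathcal E(u)>3.03\,c_n$ or satisfies \eqref{Eq:Final}. Hence $\liminf\mathfrak m_n/c_n\geq3.03$, and in particular $\mathfrak m_n>3c_n$ for $n$ large. The upper bound follows from \eqref{Eq:Upper} with $l=2$ and Lemma \ref{Lemma:A2}.
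\end{proof}

We finish by showing that the symmetry in Theorem \ref{Th:Symmetry} is lost at a finite energy level. Let $n=2l-1$, and let $\psi_\pm$ be the positive and negative parts of $f(x)=|x'|^2-|x''|^2$ on $\R^l\times\R^l$. Since $f$ is a spherical harmonic of degree two,
\[
\Vert\psi_\pm\Vert^2=\lambda|\psi_\pm|_2^2,\qquad\lambda=\frac{(n+4)(n+2)}{n(n-2)}.
\]
The supports have measure $1/2$, so H\"older's inequality gives $Y(\psi_\pm)^{n/2}\leq\lambda^{n/2}/2$. By \eqref{Eq:Upper} there is a nodal solution $u=w\circ f$ with $\mathcal E(u)\leq\lambda^{n/2}c_n$, and $\lambda^{n/2}\to e^4$.

The dimension of the space $\{Z_X: X\text{ conformal}\}$ is the same for conformally equivalent solutions. For this $u$ it is at least $l^2$, because the space contains the functions $x_ix_j\,w'(f)$ with $i\leq l<j$. For a solution depending on $d$ coordinates it is at most
\[
\dim\so(n+1,1)-\dim\so(n+1-d)\leq(d+1)(n+1).
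\]
So every solution equivalent to $u$ depends on at least $l/2-1$ coordinates. We do not know at which level between $e^2$ and $e^4$ the transition occurs.

\appendix
\section{}

Here we carry out the two computations that were postponed. The first one uses polynomial interpolation in the manner of the linear programming bounds for spherical designs \cite{ck}.

\begin{lemma}\label{Lemma:A1}
Let $\mu$ be a probability measure on $\S^2$ with $\int y\,d\mu=0$ and $\int y_iy_j\,d\mu=\delta_{ij}/3$. Then, for the family (B), $I(\mu)\geq1.11>\log3.03$.
\end{lemma}

\begin{proof}
For any unit vector $z$, the variable $t=z\cdot y$ has mean $0$ and second moment $1/3$ under $\mu$. We claim that, if $f'''\geq0$ on $[-1,1]$, then
\begin{equation}\label{Eq:Quadrature}
\tfrac14f(-1)+\tfrac34f(\tfrac13)\leq\int f(z\cdot y)\,d\mu(y)\leq\tfrac14f(1)+\tfrac34f(-\tfrac13).
\end{equation}
Indeed, both inequalities are equalities for polynomials of degree two. By the remainder formula, $f$ lies above its quadratic Hermite interpolant with nodes $-1,\frac13,\frac13$, and below the one with nodes $1,-\frac13,-\frac13$.

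The lower bound in \eqref{Eq:Quadrature}, with $f(t)=9\left(\frac{1+t}2\right)^8$, gives
\[
P_\omega\geq\frac{27}4\left(\frac23\right)^8>\frac14.
\]

Next we estimate $\E P_\omega^2$. If the unit vectors $\zeta,\zeta'\in\mathbb C^2$ lie over $y,y'\in\S^2$ in the Hopf fibration, then $|\langle\zeta,\zeta'\rangle|^2=\frac{1+y\cdot y'}2$. For a standard complex Gaussian vector $\xi\in\mathbb C^2$, Wick's formula gives
\[
\E\,|\langle\xi,\zeta\rangle|^{16}|\langle\xi,\zeta'\rangle|^{16}=(8!)^2\sum_{j=0}^8\binom8j^2|\langle\zeta,\zeta'\rangle|^{2j},\qquad\E\,|\xi|^{32}=17!.
\]
The vector $\xi/|\xi|$ is independent of $|\xi|$ and projects to a uniform point of $\S^2$. Dividing the two identities, we obtain
\[
\E\,g_\omega(y)^2g_\omega(y')^2=K(y\cdot y'),\qquad K(t):=\frac{81}{17\binom{16}8}\sum_{j=0}^8\binom8j^2\left(\frac{1+t}2\right)^j.
\]
We have $K'''\geq0$ on $[-1,1]$ and $K(1)=81/17$. Moreover, $\binom{16}8=12870$ and $\sum_j\binom8j^23^{-j}=300.09\ldots$ So the upper bound in \eqref{Eq:Quadrature} yields
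\[
\E P_\omega^2=\iint K(y\cdot y')\,d\mu\,d\mu\leq\frac{81}{17}\left(\frac14+\frac34\cdot\frac{301}{12870}\right)<1.275.
\]

Finally, the function
\[
\frac{t\log t-t+1}{(t-1)^2}=\int_0^1\frac{1-r}{1+r(t-1)}\,dr
\]
is decreasing for $t>0$, and its value at $t=1/4$ is $0.717\ldots$ Since $\E P_\omega=1$ and $P_\omega>1/4$,
\[
\E\,P_\omega\log P_\omega\leq0.72\;\E(P_\omega-1)^2\leq0.72\cdot0.275=0.198.
\]
As $h=\log9-\frac89>1.308$, we get $I(\mu)\geq1.11$.
\end{proof}

The second computation uses the familiar passage from the Sobolev quotient on $\S^n$ to the Gaussian logarithmic Sobolev functional as $n\to\infty$.

\begin{lemma}\label{Lemma:A2}
For $n$ large there are nonzero $O(2)\times O(n-1)$-invariant functions $\psi_\pm\in H^1(\S^n)$ with $\psi_+\psi_-=0$ and $Y(\psi_+)^{n/2}+Y(\psi_-)^{n/2}<6.66$.
\end{lemma}

\begin{proof}
Let $t:=\frac n2(x_1^2+x_2^2)$. Then $|\nabla t|^2=2nt(1-2t/n)$. Under $\sigma$, the variable $t$ has density $\frac{n-1}n(1-2t/n)^{(n-3)/2}$, which converges locally uniformly to $e^{-t}$.

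Let $f$ be a Lipschitz function on $[0,\infty)$ with bounded support and $\int f^2dt=1$. Set $w:=e^{t/2}f$ and $\psi:=w(t)$. Since $q-2=4/(n-2)$, as $n\to\infty$ we have
\begin{align*}
\frac n2\log\frac{\Vert\psi\Vert^2}{|\psi|_2^2}&\to4\int t\,w'^2e^{-t}dt=4\int tf'^2dt-2+\int tf^2dt,\\
\frac n2\log\frac{|\psi|_q^2}{|\psi|_2^2}&\to\int w^2\log w^2\,e^{-t}dt=\int f^2\log f^2dt+\int tf^2dt.
\end{align*}
Taking $f(t)=\varphi(t/3)/\sqrt3$, it follows that
\[
Y(\psi)^{n/2}\to M(\varphi):=3e^{-2}\exp\left(\frac43\int s\varphi'^2ds-\int\varphi^2\log\varphi^2ds\right).
\]

Let $\varphi_\pm$ be the positive and negative parts of $(1-s)e^{-s/2}$, each normalized in $L^2(0,\infty)$. This function solves $-4(s\varphi')'+s\varphi=6\varphi$. Hence $4\int s\varphi_\pm'^2=6-m_\pm$, where
\[
m_+:=\int s\varphi_+^2ds=\frac{3e-8}{e-2}=0.2155\ldots,\qquad m_-:=\int s\varphi_-^2ds=4.
\]
The exponential density has the largest entropy among the densities on $[0,\infty)$ with a given mean. So $-\int\varphi_+^2\log\varphi_+^2\leq1+\log m_+$. Also, $\varphi_-^2(1+r)=\frac12r^2e^{-r}$ for $r>0$. So $-\int\varphi_-^2\log\varphi_-^2=\log2+2\gamma$, where $\gamma$ is Euler's constant. Therefore
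\[
M(\varphi_+)+M(\varphi_-)\leq3e^{-2}\left(m_+e^{3-m_+/3}+2e^{2/3+2\gamma}\right)=6.653\ldots
\]
Cutting off $\varphi_-$ at a large value of $s$ and renormalizing changes this number by an arbitrarily small amount. This proves the lemma.
\end{proof}

\end{document}
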